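\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{de}{Definition}[section]
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\cal O}}

\begin{document}
\title{{\bf Entire curves and the Kobayashi pseudometric of Calabi-Yau hypersurfaces near degeneration}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct entire curves on Calabi-Yau hypersurfaces by smoothing infinite chains of rational curves on a nearby reducible hypersurface. With this construction we prove Kobayashi's conjecture, that the Kobayashi pseudometric of a Calabi-Yau manifold vanishes identically, for a nonempty open set of Calabi-Yau hypersurfaces in every dimension $n\geq 3$. In particular it holds for an open set of quintic threefolds.

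Our motivation is the picture of Strominger, Yau and Zaslow \cite{SYZ}, in which a Calabi-Yau manifold near the large complex limit is assembled from large pieces of $(\C^*)^n$. Ruan \cite{R} studied the symplectic side of this picture by carrying the torus fibration of the degenerate hypersurface to the smooth ones. On the metric side, special Lagrangian fibrations on most of the volume are now known to exist, by the work of Li \cite{Li} and Blum and Liu \cite{BL}. The picture also has a holomorphic side, since $(\C^*)^n$ is full of cylinders $\C^*$. But the pieces have finite size. They give long annuli, and so they show only that the Kobayashi pseudodistance is small. The real question is whether, on one {\bf fixed} smooth manifold, such annuli can be continued forever.

Kobayashi \cite{Ko} conjectured that the pseudodistance $d_X$ of a Calabi-Yau manifold is zero. This is also a basic case of Campana's conjecture on special manifolds \cite{Ca}. It is known for K3 surfaces and for large classes of hyperk\"ahler manifolds \cite{KLV}, and for manifolds with enough covering families of elliptic curves or abelian varieties. The proofs rest on such families, together with ergodicity of the monodromy action in the hyperk\"ahler case. Neither tool is available for hypersurfaces of degree $n+2$ in $\PP^{n+1}$ with $n\geq3$. They have Picard number one, and Voisin \cite{V2} showed that a covering of the general quintic by elliptic curves would contradict Clemens' conjecture. To our knowledge, Kobayashi's conjecture has not been established before for any open set of these hypersurfaces, nor has the existence of an entire curve through a general point.

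\begin{thm}\label{main}
Let $n\geq 3$. Let $f,g$ be very general forms on $\PP^{n+1}$ of degrees $\lfloor (n+2)/2\rfloor$ and $\lceil (n+2)/2\rceil$, and let $F^\circ$ be a general form of degree $n+2$. For all $F$ near $F^\circ$ and all sufficiently small $t\neq0$, every smooth Calabi-Yau hypersurface
\[
X=\{fg=tF\}\subset \PP^{n+1}
\]
has the following properties.

(i) Through every point of $X$ there are $n$ entire curves $\C\to X$ with linearly independent tangent vectors at that point.

(ii) The Kobayashi pseudodistance $d_X$ is identically zero.

These hypersurfaces form a nonempty open set, in the classical topology, whose closure contains the large complex limit $z_0z_1\cdots z_{n+1}=0$.
\end{thm}

\noindent{\bf Remark:} We do not prove the conjecture for every smooth hypersurface of degree $n+2$. Our open set is adjacent to the divisor of Tyurin degenerations $fg=0$. It comes arbitrarily close to the large complex limit, but we do not show that it fills a punctured neighborhood of it.\medskip

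The idea is as follows. The limit $fg=0$ is a union of two Fano manifolds $Y_1,Y_2$ that meet along a manifold $D$. We use rational curves in $Y_i$ all of whose intersections with $D$, except two, lie on $F^\circ=0$. We call them {\bf links}. A link enters $Y_i$ at one point of $D$ and leaves at another. From there a link in the other component continues the chain, and so on in both directions. Smoothing the nodes of the chain gives a cylinder.

There are two difficulties. First, links must be available at {\bf every} point, not only at a general one. For fixed $t$ the pseudodistance has to vanish everywhere, and an infinite chain may visit any part of $D$. Second, the gluing must work for $|t|<t_0$ with $t_0$ independent of the length of the chain, although errors grow exponentially along it. We deal with this by choosing each new link only after the previous ones have been glued. Its effect on the earlier part decays faster than the errors grow.

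In section 2 we define links and state a general criterion, theorem \ref{crit}. In section 3 we verify the criterion for hypersurfaces. Section 4 contains the local gluing, section 5 constructs the infinite chains, and section 6 completes the proofs.\medskip

\noindent{\bf Note:} Several ingredients have precedents. Clemens \cite{Cl} and Chen and Lewis \cite{CL} used degenerations to produce compact rational curves. Rational curves that meet an anticanonical divisor in two moving points underlie Voisin's self-correspondences of Calabi-Yau varieties \cite{V1}, and our chains are orbits of correspondences of this kind on $D$. Gluing finitely many curves across a double locus is the subject of the symplectic sum formula \cite{IP}. Gournay \cite{Go} glued infinite chains of spheres into cylinders inside a fixed almost complex manifold, under transversality hypotheses. The induction in section 5 is modeled on shadowing arguments in dynamics.

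\section{Background and the general criterion}

\subsection{The Kobayashi pseudodistance}

On a connected complex manifold $X$, $d_X$ is the largest pseudodistance for which all holomorphic maps from the Poincar\'e disc are distance decreasing. It is locally Lipschitz, and it vanishes between any two points of an entire curve.

\begin{lm}\label{kob}
If at every $x\in X$ the tangent vectors of the entire curves through $x$ span $T_xX$, then $d_X\equiv0$.
\end{lm}
\pf The function $d_X(x_0,\cdot)$ is locally Lipschitz and constant on entire curves. Where it is differentiable, its differential vanishes on a spanning set of complex lines, so it is zero. By Rademacher's theorem the function is constant.\qed

\subsection{Links}

Let $P$ be a projective manifold of dimension $n+1$. Let $f,g,F^\circ$ be sections of line bundles ${\cal A}$, ${\cal B}$, ${\cal A}\otimes{\cal B}$. Assume that $Y_1=\{f=0\}$ and $Y_2=\{g=0\}$ are smooth and meet transversally along $D\neq\emptyset$. We write
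\[
s=(t,F),\qquad s^\circ=(0,F^\circ),\qquad X_s=\{fg=tF\}.
\]

Let $C\subset Y_i$ be a smooth rational curve transversal to $D$. Mark two points of $C\cap D$, the {\bf ends}. Suppose that $F^\circ$ vanishes at the remaining points $q_1,\dots,q_k$ of $C\cap D$, the {\bf absorbed points}. Nothing is assumed about $F^\circ$ at the ends. Let $N$ be the normal bundle of $C$ in $Y_i$. By transversality $N_{q_j}\cong T_{q_j}D$, so $dF^\circ$ defines a linear form $\lambda_j$ on $N_{q_j}$.

\begin{de}
$C$ is a {\bf link} if all $\lambda_j$ are nonzero and the bundle
\[
N'=\ker\Big(N\to\bigoplus_j \C_{q_j}\Big)
\]
defined by them is trivial. A link {\bf through} $x$ is a link that contains $x$ and does not have $x$ as an absorbed point.
\end{de}

\begin{lm}\label{test}
Suppose $N$ is globally generated of degree $k$, and $x\in C$ is not absorbed. Then $C$ is a link if and only if
\[
\lambda=(\lambda_1,\dots,\lambda_k):H^0(N(-x))\to\C^k
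\]
is an isomorphism. In that case, for $(x',F)$ near $(x,F^\circ)$ there is a link for $F$ through $x'$, which varies continuously with $(x',F)$.
\end{lm}
\pf Both spaces have dimension $k$, and $\ker\lambda=H^0(N'(-x))$. If all $\lambda_j\neq0$ then $\deg N'=0$, and $N'$ is trivial exactly when this group vanishes. Since $H^1(N(-x))=0$, the curves near $C$ through $x'$ form a smooth family of dimension $k$. The map $\lambda$ is the differential of the $k$ equations $F(q_j)=0$ on it, so the implicit function theorem applies.\qed

When ${\cal A}\otimes{\cal B}$ is anticanonical, $\deg N=C\cdot D-2=k$ automatically. Our criterion is the following.

\begin{thm}\label{crit}
Assume the condition

{\rm (S)} for $i=1,2$ and every $x\in Y_i$, the tangent lines at $x$ of the links through $x$ span $T_xY_i$.

\noindent Then for all $s=(t,F)$ near $s^\circ$ with $t\neq0$ and $X_s$ smooth, the tangent vectors of entire curves in $X_s$ span the tangent space at every point.
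\end{thm}

\section{Links on hypersurfaces}

\begin{thm}\label{hyp}
For $f,g,F^\circ$ as in theorem \ref{main}, condition {\rm (S)} holds.
\end{thm}

In this section $Y$ is either of the two components. It has degree $a$, and the other component has degree $b$. Thus $a+b=n+2$ and $|a-b|\leq1$. The manifold $D$ is irreducible and lies in no hyperplane. We will prove the following statement about one point at a time.

\begin{prop}\label{point}
For every $x\in Y$ there is an $(n+1)$-dimensional vector space $\Lambda$ of forms of degree $n+2$ with the following property. For every nonzero $F\in\Lambda$, the tangent lines of the links for $F$ through $x$ of degree at most two span $T_xY$.
\end{prop}

\noindent{\bf Proof of theorem \ref{hyp}:} Consider the set of pairs $(x,F)$ for which these tangent lines do not span. It is constructible, and it is closed by lemma \ref{test}, so it is Zariski closed. Its fibre over $x$ is a cone that meets $\Lambda$ only at $0$, and so has codimension at least $n+1$. Since $\dim Y=n$, the set does not dominate the space of forms $F$.\qed

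\subsection{Conics through an arbitrary point}

We first assume $a\geq3$. This excludes only the quadric in the case $n=3$.

\begin{lm}\label{conic}
For every $x\in Y$ there is an irreducible family of smooth conics in $Y$ through $x$ whose general member has ample normal bundle.
\end{lm}
\pf We first recall why the lines in $Y$ through any point form a family of dimension $n-a$ (compare \cite{HRS}). In affine coordinates centered at the point, write the equation of $Y$ as $f_1+\cdots+f_a$. The lines are the common zeros of the $f_j$ in $\PP^n$. For $j\leq a\leq n$, vanishing on a given variety of dimension $n-j+1$ imposes at least $\binom{n+1}{j}\geq n+1$ conditions on $f_j$. So for general $Y$ the $f_j$ form a regular sequence at every point.

Let $y\in Y$ be general, so that the line $xy$ is not in $Y$. Let $M$ be the space of genus zero stable maps of degree two to $Y$, with two marked points mapping to $x$ and $y$. It is nonempty. Indeed, if $2a\leq n+2$, a point joined to both $x$ and $y$ by lines in $Y$ is a solution of $2a-1\leq n+1$ equations in $\PP^{n+1}$. If $2a=n+3$, then two general points of $Y$ lie on $a!\,(a-1)!/2$ conics \cite{Be}, and we specialize.

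Every component of $M$ has dimension at least $2b-1-n=n+3-2a$. The points of $M$ that are not smooth conics are pairs of lines, one through $x$ and one through $y$. As $y$ varies in $Y$, these form a family of dimension at most $2(n-a)+2$. For general $y$ they therefore have dimension at most $n+2-2a$. Hence $M$ contains a smooth conic.

So some irreducible family of smooth conics through $x$ sweeps out $Y$. By generic smoothness, $N(-x)$ is generically generated by its sections for a general member. Thus $N$ is ample.\qed

Ampleness of $N$ means that $H^0(N(-x))$ generates $N(-x)$ at every point. So the tangent direction at $x$ of a general conic of the family is general, and the conic is transversal to $D$. We order its $2b$ intersection points with $D$ and take two of them as ends, including $x$ if $x\in D$. This gives an irreducible variety $\Sigma$ of conics with $k=2b-2$ further points $q_1,\dots,q_k$. Each map $q_j:\Sigma\to D$ is dominant.

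Put $e=n-2$ if $n\geq4$, and $e=2$ if $n=3$.

\begin{lm}\label{formB}
For $C\in\Sigma$ there is a form $B$ of degree $e$ that vanishes on $C$ and for which the map $\lambda$ of lemma \ref{test}, formed with $dB$, is an isomorphism.
\end{lm}
\pf We have $\cO_C(e)\cong\cO_{\PP^1}(2e)$, and $k\leq 2e$ in all cases. For $\varphi\in{\rm Hom}(N,\cO_C(e))$, let $\Delta(\varphi)$ be the determinant of the map
\[
H^0(N(-x))\to\C^k,\qquad \xi\mapsto(\varphi(\xi)(q_j))_j .
\]
The polynomial $\Delta$ is nonzero. To see this, write $N=\bigoplus\cO_{\PP^1}(a_i)$ with $a_i\geq1$ and $\sum a_i=k$, and choose a coordinate $z$ with $x=\infty$. Take $\varphi_i=z^{a_1+\cdots+a_{i-1}}$. Then $\varphi$ identifies $H^0(N(-x))$ with the polynomials of degree less than $k$, which are determined by their values at the $q_j$.

Since $C$ is a complete intersection, every section of $N^*_{C/\PP^{n+1}}(e)$ is the differential of a form vanishing on $C$. Consider the sequence
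\[
0\to\cO_C(e-a)\to N^*_{C/\PP^{n+1}}(e)\to N^*(e)\to0 .
\]
If $e\geq a$, it shows that every $\varphi$ is of the form $dB$, and we are done.

The remaining cases are $(n,a,b)=(3,3,2)$, $(5,4,3)$ and $(4,3,3)$. In each of them $e=a-1$, so the $dB$ form a subspace of codimension at most one. It suffices to show that $\Delta$ has no linear factor. In the first two cases $N=\cO_{\PP^1}(1)^k$, and $\Delta=\det(\varphi_i(q_j))$ is a determinant of independent variables, irreducible of degree $k\geq2$.

In the third case $N=\cO_{\PP^1}(1)^2\oplus\cO_{\PP^1}(2)$. Here $\varphi_1,\varphi_2$ are binary cubics and $\varphi_3$ is a binary quadric. Up to a constant, $\Delta$ is the determinant of the four cubics $\varphi_1,\varphi_2,z_0\varphi_3,z_1\varphi_3$. This is $SL_2$-invariant, and hence so is each of its irreducible factors. But there is no invariant linear form on the space of triples $(\varphi_1,\varphi_2,\varphi_3)$.\qed

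\noindent{\bf Proof of proposition \ref{point} for $a\geq3$:} Choose $2n$ general members $C_1,\dots,C_{2n}$ of $\Sigma$. We call their points $q_j$ the absorbed points. By generality the following three statements hold.

(a) Any $n$ of the tangent lines $T_xC_i$ span $T_xY$.

(b) Any $n+1$ absorbed points taken from different conics are linearly independent.

(c) For each $i$ there is a form $A_i$ of degree $n+1-e$ that vanishes at the absorbed points of all the other conics, and at no absorbed point of $C_i$.

To check (c), it is enough to find $A_i$ vanishing at the $(2n-1)k$ points of the other conics and not identically on $D$. The absorbed points of a general $C_i$ then avoid its zeros. For $n\geq4$ the degree of $A_i$ is three, and
\[
(2n-1)k\leq(2n-1)(n+1)<\binom{n+4}{3}-2\leq h^0(\cO_D(3)).
\]
For $n=3$ the degree is two, and $(2n-1)k=10<14=h^0(\cO_D(2))$.

Let $V$ be the space of forms of degree $n+1$ that vanish at all the absorbed points. If $B_i$ is given by lemma \ref{formB} for $C_i$, then $A_iB_i\in V$, and its map $\lambda$ on $C_i$ is an isomorphism. Hence a general $G\in V$ has this property on all the $C_i$ at once.

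By (b), only finitely many hyperplanes contain absorbed points of $n+1$ different conics. Choose an $(n+1)$-dimensional space $\Lambda_1$ of linear forms that contains none of their equations, and put $\Lambda=G\cdot\Lambda_1$. A nonzero $l\in\Lambda_1$ is nonzero at all the absorbed points of at least $n$ of the conics. By lemma \ref{test} these conics are links for $Gl$. By (a) their tangent lines span $T_xY$.\qed

\subsection{The quadric threefold}

\noindent{\bf Proof of proposition \ref{point} for $a=2$:} Here $n=3$ and $D$ is a very general K3 surface of degree six. By the Noether-Lefschetz theorem its Picard group is generated by $\cO(1)$.

The lines in $Y$ through $x$ sweep out a quadric cone, the tangent hyperplane section of $Y$ at $x$. Any three of them span $T_xY$. The cone meets $D$ in a hyperplane section $\Gamma$, which is an integral curve of degree six lying in only one hyperplane. For all but finitely many $q\in\Gamma$, the line $xq$ is transversal to $D$. Take $q$ as its absorbed point. By lemma \ref{test}, the line is a link for $F$ exactly when $F|_\Gamma$ has a simple zero at $q$.

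A general quartic $G$ has 24 simple zeros at such points of $\Gamma$. Let $\Lambda_1$ be a four-dimensional space of linear forms that does not contain the equation of the tangent hyperplane, and put $\Lambda=G\cdot\Lambda_1$. A nonzero $l\in\Lambda_1$ vanishes at no more than six of the 24 points. The others give at least six distinct links for $Gl$ through $x$.\qed

\section{Gluing across the double locus}

We return to the setting of theorem \ref{crit}.

\subsection{Tubes}

\begin{lm}\label{tube}
Let $C\subset Y_i$ be a link. There are a ball $B\subset\C^{n-1}$ centered at $0$ and a holomorphic map $\Phi:\PP^1\times B\to Y_i$ with the following properties.

(i) $\Phi(\cdot,0)$ is an isomorphism onto $C$ that takes $0$ and $\infty$ to the ends. Near $\{0\}\times B$ and $\{\infty\}\times B$, the map $\Phi$ is an open embedding in which these two sets correspond to $D$.

(ii) Near any compact subset of $\C^*\times B$, and for $s$ near $s^\circ$, there are maps $\Psi_s$ with values in $X_s$, holomorphic in all variables including $s$, such that $\Psi_{s^\circ}=\Phi$. Near a point of $C\setminus D$ they are coordinate charts of $X_s$.
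\end{lm}
\pf Say $i=1$. In a neighborhood of $C$ in $Y_1$, blow up the submanifold $\{g=F^\circ=0\}$ near the absorbed points only. The strict transform of $C$ has normal bundle $N'$, which is trivial. It meets the strict transform of $D$ only at the two ends, and does so transversally. By Kodaira's theorem \cite{Kd} it has a neighborhood $\PP^1\times B$ fibred by its deformations. The strict transform of $D$ cuts out two disjoint sections, which we move to $0$ and $\infty$. This gives (i).

On $\C^*\times B$ the quotient $\kappa=F^\circ/g$ is holomorphic. Consider the space
\[
{\cal X}=\{(x,\kappa,s)\ |\ \kappa\in{\cal A}_x,\ \ F(x)=\kappa g(x),\ \ f(x)=t\kappa\}.
\]
Its fibre over $s$ maps to $X_s$, and the map is an isomorphism where $g\neq0$. The map $(\Phi,\kappa)$ embeds $\C^*\times B$ as an open subset of the fibre over $s^\circ$. Along this subset the equations of the fibre are independent; at an absorbed point this is the condition $\lambda_j\neq0$. So the projection from ${\cal X}$ to the $s$-space is a submersion there.

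The Stein submanifold $\C^*\times B$ has a Stein neighborhood in ${\cal X}$ with a holomorphic retraction onto it, by the theorems of Siu and Docquier-Grauert \cite[Chapter 3]{Fo}. The retraction and the projection together trivialize ${\cal X}$ near compact subsets. This gives (ii).\qed

We call $\Phi$ a {\bf tube}, and its second variable the {\bf parameter}. After shrinking and rescaling, $B=B_3$, where $B_j$ denotes the ball of radius $j$. The end $z=0$ is the {\bf entry} and the end $z=\infty$ is the {\bf exit}. Either end of a link may be taken as the entry. The {\bf local variable} at an end is $z$ or $1/z$ respectively.

\subsection{Junctions}

Suppose a tube in $Y_1$ and a tube in $Y_2$ have ends at the same point of $D$. Near that point there are coordinates $(u,v,y)\in\C\times\C\times\C^{n-1}$ on $P$ with the following properties. The two components are $v=0$ and $u=0$. On $v=0$, the function $u$ is the local variable of the tube lying there, and $y$ is its parameter. On $u=0$, the function $v$ is the local variable of the other tube, and $y$ is a locally biholomorphic function of its parameter. Indeed, these prescriptions agree on $D$, so they define functions on $Y_1\cup Y_2$, which extend to $P$. Either of the two tubes can be the one on $v=0$.

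We call such a chart a {\bf junction}. In a junction,
\[
X_s=\{uv=tF_s(u,v,y)\}
\]
with $F_s$ holomorphic in all variables. The function $F_s$ is allowed to vanish.

Only finitely many tubes and junctions will occur. Fix $0<r<1$ so small that each junction contains the range $|u|,|v|\leq2r$ over the relevant compact set of values of $y$. For small $t$, the part of $X_s$ in a junction with $|u|\geq r/2$ is a graph over $(u,y)$, and similarly for $v$.

Let $W$ be the Banach algebra of series $\sum c_m\zeta^m$ with $\sum|c_m|r^m<\infty$, regarded as functions on the circle $|\zeta|=r$. Let $W_+$ be the subspace with only positive powers. Let $W_A$ be the algebra of series $\sum c_mz^m$ with $\sum|c_m|r^{-|m|}<\infty$, regarded as functions on the annulus $A=\{r\leq|z|\leq1/r\}$. Substitution into holomorphic functions is a holomorphic operation on these algebras.

\subsection{Cores and necks}

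For $\xi=(\xi_1,\xi_2)\in W_A\times W_A^{n-1}$ close to a constant $(0,b)$, we call the map
\[
\phi:A\to X_s,\qquad \phi(z)=\Psi_s\big(z(1+\xi_1(z)),\,\xi_2(z)\big)
\]
a {\bf core}. Consider one end of the tube, with local variable $\zeta$, and a junction at that end. Write $u$ for the junction coordinate that restricts to $\zeta$. We say that $\phi$ has {\bf boundary data} $(\eta,\sigma,T)$ there if
\begin{equation}\label{bd}
(u,y)\circ\phi=\big(\zeta+\alpha(\zeta),\ \eta+h(\zeta)+T(\zeta)\big)\quad\mbox{on }|\zeta|=r .
\end{equation}
Here $\eta\in\C^{n-1}$, $\sigma=(\alpha,h)\in W_+\times W_+^{n-1}$, and $T\in W^{n-1}$. We call $T$ the {\bf tail}. Given $\phi$ and $T$, such data exist exactly when $(u\circ\phi)/\zeta$ and $y\circ\phi-T$ contain no negative powers of $\zeta$. They are then unique.

\begin{lm}\label{core}
Fix a tube, a junction at each of its ends, and a parameter $b$ whose two end points lie in these junctions. Let $\eta^\circ$ be the $y$-coordinate of the entry point.

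(i) For $(s,\eta,T,T')$ near $(s^\circ,\eta^\circ,0,0)$ there is a unique core with $\xi$ near $(0,b)$ that has boundary data of the form $(\eta,\sigma,T)$ at the entry, with $\frac{d\alpha}{d\zeta}(0)=0$, and of the form $(\eta',\sigma',T')$ at the exit.

(ii) The same holds if, instead of prescribing $\eta$ and $\frac{d\alpha}{d\zeta}(0)$, we require $\xi(z_*)=(0,b_*)$ for a given $(z_*,b_*)$ near $(1,b)$.

In both cases $\xi$ and the boundary data depend holomorphically on the given quantities. When $s=s^\circ$ and $T=T'=0$, the function $\xi$ is a constant with $\xi_1=0$, and $\sigma=\sigma'=0$.
\end{lm}
\pf At $s=s^\circ$, the loop $((u\circ\phi)/\zeta,\,y\circ\phi)$ equals
\[
(1+\xi_1,\ \chi(\xi_2))\ \mbox{ at the entry},\qquad ((1+\xi_1)^{-1},\ \chi'(\xi_2))\ \mbox{ at the exit},
\]
where $\chi$ and $\chi'$ are local biholomorphisms. So for $T=T'=0$ the constants $\xi=(0,\xi_2)$ are solutions.

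Linearize at $(0,b)$. Up to invertible constant matrices, the condition at the entry prescribes the negative powers of $z$ in the variation of $\xi$. The condition at the exit prescribes the positive powers. The remaining condition in (i) or (ii) prescribes the constant term. The linearization is therefore an isomorphism, and the implicit function theorem applies.\qed

In a junction, take $\eta\in\C^{n-1}$ and small $\sigma=(\alpha,h)$ and $\tilde\sigma=(\tilde\alpha,\tilde h)$. They define a surface
\[
S(\zeta,\omega)=\big(\zeta+\alpha(\zeta),\ \omega+\tilde\alpha(\omega),\ \eta+h(\zeta)+\tilde h(\omega)\big),\qquad|\zeta|,|\omega|\leq r .
\]
We call the curve $S^{-1}(X_s)$ a {\bf neck}.

\begin{lm}\label{neck}
For small $t$, the neck is an annulus or a pair of discs meeting at a node. Its boundary circles are parametrized by $|\zeta|=r$ and $|\omega|=r$, and on them
\[
(u,y)=(\zeta+\alpha,\ \eta+h+T),\qquad(v,y)=(\omega+\tilde\alpha,\ \eta+\tilde h+\tilde T)
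\]
respectively. The tails $T,\tilde T\in W^{n-1}$ are holomorphic functions of $(s,\eta,\sigma,\tilde\sigma)$. On a fixed small neighborhood, their size and their Lipschitz constants in $(\eta,\sigma,\tilde\sigma)$ are $O(|t|)$.
\end{lm}
\pf Divide the equation of the neck by the unit $(1+\alpha/\zeta)(1+\tilde\alpha/\omega)$. It becomes
\[
\zeta\omega=tH(\zeta,\omega)
\]
with $H$ uniformly bounded. By Rouch\'e's theorem, over $r/4\leq|\zeta|\leq r$ the neck is a graph $\omega=\omega(\zeta)=O(t)$. The same holds with $\zeta$ and $\omega$ exchanged. On the bidisc of radius $r/2$, the holomorphic Morse lemma brings the equation to the form $\zeta\omega=\tau$ by a change of variables close to the identity. This proves the first statement.

On $|\zeta|=r$, the implicit function theorem in $W$ shows that $\omega(\zeta)$ depends holomorphically on the data. It vanishes when $t=0$. The same is then true of $T=\tilde h(\omega(\zeta))$, and by symmetry of $\tilde T$. The Schwarz lemma in $t$ and the Cauchy estimates give the bounds.\qed

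Suppose that the boundary data of a core agree with those on one side of a neck. Then the two boundary loops coincide, because $X_s$ is a graph over $(u,y)$ there. The core and the neck are parametrized by $\zeta$ on opposite sides of the circle $|\zeta|=r$. By Morera's theorem they join to a single holomorphic curve.

\section{Construction of infinite chains}

Assume (S), and fix $x^\circ\in Y_1\cup Y_2$. If $x^\circ\notin D$, a {\bf seed} is a link through $x^\circ$. If $x^\circ\in D$, a seed is a pair of links through $x^\circ$, one in each component. Let $\Theta\subset T_{x^\circ}P$ be the line or the plane spanned by the tangent lines of the seed.

\begin{prop}\label{chain}
Fix a seed. For $(s,x)$ near $(s^\circ,x^\circ)$ with $x\in X_s$, there is a holomorphic map to $X_s$ from a nodal Riemann surface, all of whose components are isomorphic to $\PP^1$, $\C$ or $\C^*$, with the following property.

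(i) If $x^\circ\notin D$, the map passes through $x$ as an immersion, and its tangent line there tends to $\Theta$ as $(s,x)\to(s^\circ,x^\circ)$.

(ii) If $x^\circ\in D$, a piece of the surface is mapped isomorphically onto the germ at $x$ of $S\cap X_s$. Here $S$ is a smooth surface through $x$, and $T_xS$ tends to $\Theta$ as $(s,x)\to(s^\circ,x^\circ)$.
\end{prop}

The proof occupies the rest of this section.

\subsection{A finite supply of pieces}

By (S), every point of $D$ is an end of a link in each $Y_i$. Since $D$ is compact, we can choose finitely many tubes in each $Y_i$ whose entry points with parameter in $B_1$ cover $D$. We add the tubes of the seed to this list. If $x^\circ\notin D$, we add the seed tube with both orientations, normalized so that $\Phi(1,0)=x^\circ$. If $x^\circ\in D$, we take $x^\circ$ as the entry of both seed tubes, and fix a junction there.

Take a tube in the list, called incoming, and a parameter $b\in\bar B_2$. The exit point is the entry point of a tube in the other component, called outgoing, with parameter in $B_1$. Choose a junction $J$ at this point in which $y$ is the incoming parameter. Choose a closed ball $K_J$ about $b$ so small that the ball of twice the radius lies in the junction and corresponds to outgoing parameters in $B_2$.

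By compactness, for each incoming tube finitely many of the $K_J$ cover $\bar B_2$. We keep only those junctions. Let $\delta$ be the smallest radius of the $K_J$. Now fix $r$ as in section 4.

We will apply lemma \ref{core}(i) to a junction $J$, its outgoing tube, and a junction $J'$ at the exit of that tube. The base point $\eta^\circ$ will be within $\delta/2$ of $K_J$, and its parameter $b$ will lie in $K_{J'}$. These data form a compact set. So the neighborhoods and the bounds in lemmas \ref{core} and \ref{neck} can be taken uniform.

\subsection{The central block}

We construct a piece through $x$ with two exits. At each exit we fix a junction $J_1^\pm$ from our list with $0\in K_{J_1^\pm}$. The piece will depend holomorphically on the two tails $T^\pm$ at these exits.

If $x^\circ\notin D$, write $x=\Psi_s(z_*,b_*)$ and take the core of lemma \ref{core}(ii).

If $x^\circ\in D$, the block consists of a neck in the junction at $x^\circ$ and the two adjacent cores. The unknowns are the constant $\eta$ of the neck and its tails $T,\tilde T$. Given these and $T^\pm$, lemma \ref{core}(i) provides the two cores, and hence $\sigma$ and $\tilde\sigma$. Define $\zeta_*$ and $\omega_*$ near $0$ by
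\[
\zeta_*+\alpha(\zeta_*)=u(x),\qquad\omega_*+\tilde\alpha(\omega_*)=v(x).
\]
We require that $(T,\tilde T)$ be the tails given by lemma \ref{neck}, and that
\[
\eta=y(x)-h(\zeta_*)-\tilde h(\omega_*).
\]
At $(s^\circ,x^\circ)$ we have $t=0$ and $\zeta_*=\omega_*=0$. So there the right sides of these equations do not depend on the unknowns, and the implicit function theorem solves the system. The surface $S$ of the neck passes through $x$ by construction.

In both cases, as $(s,x,T^\pm)\to(s^\circ,x^\circ,0)$, the block tends to the seed. The data $\eta$ and $\sigma$ at both exits tend to $0$, and the tangent line of the core, or the tangent plane of $S$, tends to $\Theta$.

\subsection{The matching equations}

To each exit of the block we attach a half-chain
\[
\mbox{neck }1,\ \ \mbox{core }1,\ \ \mbox{neck }2,\ \ \mbox{core }2,\ \ \dots
\]
Neck $k$ lies in a junction $J_k$, and core $k$ lies in the outgoing tube of $J_k$. We treat the two half-chains simultaneously and omit the sign $\pm$.

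The unknowns at neck $k$ are its constant $\eta_k$ and its pair of tails $c_k$. By lemma \ref{core}(i), core $k$ is determined by $\eta_k$, $c_k$ and $c_{k+1}$. It determines the constant at its exit, and one $\sigma$ for each adjacent neck. Lemma \ref{neck} then determines the tails. So all the pieces fit together exactly when
\begin{equation}\label{sys}
\eta_{k+1}=E_k(\eta_k,c_k,c_{k+1}),\qquad c_k=R_k(\eta_{k-1},\eta_k,c_{k-1},c_k,c_{k+1}).
\end{equation}
In $E_0$ and $R_1$, which involve the block, the variables $(\eta_0,c_0)$ are replaced by the tails $c_1$ of the other half-chain.

By the uniformity noted above, there are constants $0<\delta_1\leq\delta/2$ and $L\geq1$, independent of the choice of junctions, such that the following hold for $(s,x)$ near $(s^\circ,x^\circ)$. The maps are defined when each $\eta_k$ is within $\delta_1$ of the base point of core $k$ and each $|c_k|\leq\delta_1$. In each variable, $E_k$ is Lipschitz with constant $L$, and $R_k$ is Lipschitz with constant $L|t|$. Moreover $|R_k|\leq L|t|$. Finally, at the base point $\eta^\circ$ with parameter $b$,
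\[
|E_k(\eta^\circ,0,0)-b|\leq L|s-s^\circ|,\qquad |E_0(0,0)|\leq L\big(|s-s^\circ|+{\rm dist}(x,x^\circ)\big).
\]
Put
\[
\theta=\frac1{6L},\qquad \mu=\frac{L}{\theta^{2}}\big(|s-s^\circ|+{\rm dist}(x,x^\circ)\big).
\]
From now on we assume $2\mu\leq\delta_1$ and $10L|t|\leq\theta$.

\subsection{Induction on the length}

{\bf Stage} $\ell$ is the system (\ref{sys}) for the unknowns $\eta_1,\dots,\eta_{\ell+1}$ and $c_1,\dots,c_\ell$, with $c_{\ell+1}=0$. Stage $0$ is solved by $\eta_1=E_0(0,0)$, which is within $\mu$ of $K_{J_1}$.

Suppose stage $\ell-1$ is solved, with $\eta_\ell$ within $2\mu$ of $K_{J_\ell}$. We take this value of $\eta_\ell$ as the base point of core $\ell$. Its parameter $b$ in the outgoing tube lies in $B_2$. {\bf Only now} do we choose the next junction $J_{\ell+1}$, so that $b\in K_{J_{\ell+1}}$.

As an approximate solution of stage $\ell$, take the solution of stage $\ell-1$, together with $c_\ell=0$ and $\eta_{\ell+1}=b$. Only two equations can fail on each half-chain. The equation for $c_\ell$ fails by at most $L|t|$, and the equation for $\eta_{\ell+1}$ fails by at most $L|s-s^\circ|$.

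Put $w_k=\theta^{\ell+1-k}$, and measure a change of the unknowns by
\[
\|\Delta\|=\max_{k,\pm}\ \max\left(\frac{|\Delta\eta_k|}{w_k},\ \frac{|\Delta c_k|}{\theta w_k}\right).
\]
The error of the approximate solution has norm at most $\mu$. The right side of (\ref{sys}) is a contraction with constant $1/2$ in this norm, because
\[
|\Delta E_k|\leq L(w_k+\theta w_k+\theta w_{k+1})\|\Delta\|\leq3L\theta\,w_{k+1}\|\Delta\|=\tfrac12w_{k+1}\|\Delta\|
\]
and
\[
|\Delta R_k|\leq5L|t|\,w_k\|\Delta\|\leq\tfrac12\theta w_k\|\Delta\|.
\]
The same bounds hold for $E_0$ and $R_1$. So stage $\ell$ has a solution at distance at most $2\mu$ from the approximate one, provided that this ball lies in the domain of the maps.

It does, by induction. Stage $\ell$ moves $\eta_k$ and $c_k$ by at most $2\mu\theta^{\ell+1-k}$. Over all stages $\ell\geq k$, the distance of $\eta_k$ from its base point, and the size of $c_k$, are therefore at most
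\[
2\mu\sum_{\ell\geq k}\theta^{\ell+1-k}\leq\mu<\delta_1 .
\]
The new value $\eta_{\ell+1}$ is within $2\mu$ of $b\in K_{J_{\ell+1}}$. This completes the induction.

The same estimate shows that every unknown converges as $\ell\to\infty$. The limit solves the infinite system (\ref{sys}), and it satisfies $|c_k|\leq\mu$ for all $k$.

\subsection{The conformal type}

Gluing the block and all the cores and necks, we obtain a holomorphic map to $X_s$ from a chain of annuli and pinched annuli that is infinite in both directions. Each component of this nodal surface is topologically a sphere, a plane or an annulus. Each of its noncompact ends contains infinitely many cores. These are disjoint essential annuli, all of the same modulus. Moduli of such annuli are superadditive, so the end has infinite modulus and is conformally a puncture. Hence each component is $\PP^1$, $\C$ or $\C^*$.

As $(s,x)\to(s^\circ,x^\circ)$ we have $\mu\to0$, so the tails $T^\pm$ of the block tend to zero. Statements (i) and (ii) follow from section 5.2. This proves proposition \ref{chain}.\qed

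\section{Entire curves through every point}

\noindent{\bf Proof of theorem \ref{crit}:} Suppose the theorem is false. Then there are $s_j\to s^\circ$ with $t_j\neq0$ and $X_{s_j}$ smooth, and points $x_j\in X_{s_j}$ at which the tangent vectors of entire curves do not span. After passing to a subsequence, $x_j\to x^\circ\in Y_1\cup Y_2$, and the hyperplanes $T_{x_j}X_{s_j}$ converge to a hyperplane $H\subset T_{x^\circ}P$.

Any point of $\PP^1$, $\C$ or $\C^*$ is the image of $0$ under an unramified holomorphic map from $\C$. So the tangent line of a curve from proposition \ref{chain}, at a smooth point where it is immersed, is the tangent line of an entire curve.

Suppose $x^\circ\notin D$. By (S) there are $n$ links through $x^\circ$ with independent tangent lines. Use each of them as a seed. For large $j$ we obtain $n$ entire curves through $x_j$ with independent tangent lines. This is a contradiction.

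Suppose $x^\circ\in D$. Write $H=\ker\nu$ and $T_i=T_{x^\circ}Y_i$, and consider the bilinear map
\[
\beta:T_1\times T_2\to H,\qquad\beta(e_1,e_2)=\nu(e_2)e_1-\nu(e_1)e_2 .
\]
Its values span $H$. Indeed, $T_1+T_2=T_{x^\circ}P$, so by symmetry we may assume $\nu|_{T_2}\neq0$. Choose $e_2\in T_2\setminus T_1$ with $\nu(e_2)\neq0$. Then $\beta(\cdot,e_2)$ is injective on $T_1$, and $\dim T_1=\dim H$.

By (S) and bilinearity, there are $n$ seeds whose tangent vectors $(e_1,e_2)$ give a basis of $H$ under $\beta$. For each of these seeds the plane $\Theta$ is transversal to $H$, and $\Theta\cap H=\C\,\beta(e_1,e_2)$. So for large $j$ the surface $S$ of proposition \ref{chain}(ii) is transversal to $X_{s_j}$ at $x_j$. The curve $S\cap X_{s_j}$ is then smooth at $x_j$, and its tangent line tends to $\C\,\beta(e_1,e_2)$. Again we obtain $n$ entire curves through $x_j$ with independent tangent lines, a contradiction.\qed

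\noindent{\bf Proof of theorem \ref{main}:} Statement (i) follows from theorems \ref{hyp} and \ref{crit}. Statement (ii) then follows from lemma \ref{kob}.

For fixed $f$ and $g$, the forms $fg-tF$ with $F$ near $F^\circ$ and $t\neq0$ small make up an open set. It stays open and nonempty when we remove the singular hypersurfaces, and its closure contains $fg$. Take the union of these sets over all admissible $(f,g,F^\circ)$. Very general pairs $(f,g)$ are dense, so the closure of the union contains every product of two forms of the given degrees. In particular it contains $z_0z_1\cdots z_{n+1}$.\qed

\noindent{\bf Remark:} Theorem \ref{crit} does not use that $P$ is a projective space. It applies to any degeneration $fg=tF$ for which (S) can be checked. Condition (S) concerns only rational curves on the two components.\medskip

\noindent{\bf Question:} Does theorem \ref{main} hold on a full punctured neighborhood of the large complex limit of a Calabi-Yau hypersurface in a toric variety? There the compact manifold $D$ should be replaced by the base of the SYZ fibration, and chains of links by broken lines in it. The main new problem is to reach the points near the deepest strata of the limit.

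\begin{thebibliography}{KLV}
\bibitem[Be]{Be} Beauville, A., ``Quantum cohomology of complete intersections'', {\it Mat. Fiz. Anal. Geom.} 2 (1995), 384-398.
\bibitem[BL]{BL} Blum, H. and Liu, Y., ``Valuative independence for Calabi-Yau varieties'', arXiv:2604.27890.
\bibitem[Ca]{Ca} Campana, F., ``Orbifolds, special varieties and classification theory'', {\it Ann. Inst. Fourier} 54 (2004), 499-630.
\bibitem[CL]{CL} Chen, X. and Lewis, J.D., ``Density of rational curves on K3 surfaces'', {\it Math. Ann.} 356 (2013), 331-354.
\bibitem[Cl]{Cl} Clemens, H., ``Homological equivalence, modulo algebraic equivalence, is not finitely generated'', {\it Publ. Math. IHES} 58 (1983), 19-38.
\bibitem[Fo]{Fo} Forstneri\v{c}, F., {\it Stein Manifolds and Holomorphic Mappings}, second edition, Springer, 2017.
\bibitem[Go]{Go} Gournay, A., ``Complex surfaces and interpolation on pseudo-holomorphic cylinders'', arXiv preprint, 2010.
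\bibitem[HRS]{HRS} Harris, J., Roth, M. and Starr, J., ``Rational curves on hypersurfaces of low degree'', {\it J. Reine Angew. Math.} 571 (2004), 73-106.
\bibitem[IP]{IP} Ionel, E.-N. and Parker, T.H., ``The symplectic sum formula for Gromov-Witten invariants'', {\it Ann. of Math.} 159 (2004), 935-1025.
\bibitem[KLV]{KLV} Kamenova, L., Lu, S. and Verbitsky, M., ``Kobayashi pseudometric on hyperk\"ahler manifolds'', {\it J. London Math. Soc.} 90 (2014), 436-450.
\bibitem[Ko]{Ko} Kobayashi, S., ``Intrinsic distances, measures and geometric function theory'', {\it Bull. Amer. Math. Soc.} 82 (1976), 357-416.
\bibitem[Kd]{Kd} Kodaira, K., ``A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds'', {\it Ann. of Math.} 75 (1962), 146-162.
\bibitem[Li]{Li} Li, Y., ``Valuative independence and metric SYZ conjecture'', arXiv:2605.00516.
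\bibitem[R]{R} Ruan, W.-D., ``Lagrangian torus fibration and mirror symmetry of Calabi-Yau hypersurface in toric variety'', arXiv preprint, July 2000.
\bibitem[SYZ]{SYZ} Strominger, A., Yau, S.-T. and Zaslow, E., ``Mirror symmetry is T-duality'', {\it Nuclear Phys. B} 479 (1996), 243-259.
\bibitem[V1]{V1} Voisin, C., ``Intrinsic pseudo-volume forms and K-correspondences'', in {\it The Fano Conference}, Univ. Torino, 2004, 761-792.
\bibitem[V2]{V2} Voisin, C., ``On some problems of Kobayashi and Lang; algebraic approaches'', in {\it Current Developments in Mathematics, 2003}, International Press, 53-125.
\end{thebibliography}
\end{document}
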